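\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\renewcommand{\theenumi}{{\upshape(\roman{enumi})}}
\renewcommand{\labelenumi}{\theenumi}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{definition*}{Definition}

\newcommand{\stX}{\mathscr{X}}
\newcommand{\stXt}{\widetilde{\mathscr{X}}}
\newcommand{\stR}{\mathscr{R}}
\newcommand{\stRt}{\widetilde{\mathscr{R}}}
\newcommand{\stU}{\mathscr{U}}
\newcommand{\stG}{\mathscr{G}}
\newcommand{\stP}{\mathscr{P}}
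\newcommand{\sO}{\mathcal{O}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sJ}{\mathcal{J}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sQ}{\mathcal{Q}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\red}{\mathrm{red}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Moduli spaces for stacks with arbitrary stabilizers]
{Existence of moduli spaces for stacks with arbitrary stabilizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give necessary and sufficient conditions for an algebraic stack to have a
separated topological moduli space, with no hypothesis on its stabilizers. In
positive characteristic the conditions are valuative, and there is a version of
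Nakai--Moishezon type that produces projective moduli spaces. We also show that
existence and uniqueness of limits alone do not suffice. This builds on work of
Artin, Keel, Koll\'ar and Sastry--Seshadri.
\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a reductive group acting on an affine variety $\Spec A$. The map
$[\Spec A/G]\to \Spec A^G$ is universally closed, and it identifies two orbits
exactly when their closures meet. Moduli spaces of more general stacks are built
by gluing such quotients in the \'etale topology. What makes the gluing possible
is Luna's fundamental lemma~\cite{luna}, whose general form for stacks with good
moduli spaces is due to Rydh~\cite{rydh}. This method underlies the Keel--Mori
theorem~\cite{keel-mori} and the theorem of Alper, Halpern-Leistner and
Heinloth~\cite{ahh}: in characteristic zero, a stack of finite type with affine
diagonal has a separated good moduli space if and only if it is
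$\Theta$-reductive and S-complete. In positive characteristic, their theorem
assumes that local charts with reductive groups exist.

When the stabilizers are not reductive, there are in general no local quotients
to glue. Non-reductive invariant theory~\cite{bdhk} and its versions for
stacks~\cite{modin,cooper-modin} construct moduli spaces when there is a
contracting $\Gm$-action that grades the unipotent stabilizers, and these
stabilizers vary flatly.

In this article we determine which stacks have a separated moduli space, without
assuming anything about the stabilizers.

\subsection*{Topological moduli spaces}
We work over an algebraically closed field $k$. A \emph{stack} is a
quasi-separated algebraic stack of finite type over $k$. A \emph{space} is a
separated algebraic space of finite type over $k$. A \emph{point} is a
$k$-point, unless it is called generic or associated. Two points of a stack are
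\emph{S-equivalent} if their closures meet.

A \emph{separated topological moduli space} of a stack $\stX$ is a universally
closed morphism $\pi\colon \stX\to X$ to a space, such that
$\pi_*\sO_\stX=\sO_X$ and the fiber over each point has exactly one closed point.
It is initial among maps to spaces (Corollary~\ref{C:stein}), and its points are
the S-equivalence classes. Separated good and adequate moduli
spaces~\cite{alper-good,alper-adequate} are examples. The name is borrowed from
forthcoming work of Rydh, see~\cite[\S1.1]{cooper-modin} and~\cite[\S4]{fwz};
his notion may ask for more than these three properties.

A \emph{relation} on $\stX$ is a closed substack $\stR\subseteq\stX\times\stX$
through which the diagonal factors and whose points form an equivalence
relation. We write $p_1,p_2\colon\stR\to\stX$ for the projections. A subset is
\emph{saturated} if it is a union of classes. A \emph{quotient} is a universally
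closed morphism $\pi\colon\stX\to X$ to a space, such that $\pi p_1=\pi p_2$ and
the non-empty fibers of $\pi$ are the classes.

An \emph{arc} is a morphism $a\colon\Spec k[[t]]\to\stX$. For an ideal $\sI$ we
let $\ord_a\sI\in\mathbb{N}\cup\{\infty\}$ be the order of the ideal that $\sI$
generates in $k[[t]]$. The \emph{contact order} of two arcs is
\[
\delta(a,b)=\ord_{(a,b)}\sI_\stR,
\]
where $\sI_\stR$ is the ideal of $\stR$. We write $a\sim b$ if
$\delta(a,b)=\infty$, that is, if $(a,b)$ is an arc of $\stR$.

\begin{definition*}
We say that a relation $\stR$
\begin{enumerate}
\item is \emph{proper} if $p_1$ and $p_2$ are universally closed;
\item is \emph{metric} if $\delta(a,b)=\delta(a',b')$ whenever $a\sim a'$ and
  $b\sim b'$; and
\item \emph{has generic quotients} if every non-empty closed substack of $\stX$,
  reduced or not, has a non-empty saturated open substack that admits a quotient
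  by the restriction of $\stR$.
\end{enumerate}
\end{definition*}

Our main result is the following.

\begin{theoremalpha}\label{T:MAIN}
A stack $\stX$ has a separated topological moduli space if and only if the
S-equivalent pairs are the points of a closed substack
$\stR\subseteq\stX\times\stX$, containing the diagonal, such that
\begin{enumerate}
\item\label{TI:proper} $\stR$ is proper,
\item\label{TI:metric} $\stR$ is metric, and
\item\label{TI:generic} $\stR$ has generic quotients.
\end{enumerate}
Moreover
\begin{enumerate}\renewcommand{\theenumi}{{\upshape(\arabic{enumi})}}
\item If $k$ has positive characteristic, then~\ref{TI:generic} follows
  from~\ref{TI:proper}.
\item If $\stR$ is a scheme-theoretic equivalence relation, then~\ref{TI:metric}
  is automatic.
\item If $\stX$ is universally closed over $k$, then~\ref{TI:proper} is
  automatic.
\end{enumerate}
\end{theoremalpha}

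In positive characteristic the criterion is thus valuative. Closedness of
S-equivalence says that limits are unique up to S-equivalence.
Condition~\ref{TI:proper} says that if a one-parameter family has a limit, then
so has every S-equivalent family, after a base change.
Condition~\ref{TI:metric} says that the distance $e^{-\delta(a,b)}$ does not
depend on which limits were chosen. The stabilizers can be non-reductive,
non-reduced or non-affine, their dimensions can jump, and $\stX$ need not be
locally a quotient stack.

The theorem does not say how to find the scheme structure on $\stR$, and in
characteristic zero~\ref{TI:generic} is a real restriction. We will see below
that neither~\ref{TI:metric} nor~\ref{TI:generic} can be dropped.
See Corollary~\ref{C:finite-classes} for a version for coarser relations.

\subsection*{Applications in positive characteristic}
Combining (1)--(3), we find that a moduli space exists as soon as the closed
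points can be told apart by a closed equivalence relation.

\begin{corollaryalpha}\label{C:SCHEMATIC}
Let $k$ have positive characteristic and let $\stX$ be universally closed over
$k$. The following are equivalent
\begin{enumerate}
\item $\stX$ has a proper topological moduli space;
\item there is a closed scheme-theoretic equivalence relation
  $\stR\subseteq\stX\times\stX$ that does not identify two distinct closed
  points.
\end{enumerate}
\end{corollaryalpha}

The choice of a scheme structure can be avoided altogether if a suitable line
bundle is available. A \emph{family} over a reduced scheme $T$ is a collection of
maps $T_i\to\stX$, defined on an open cover, that are pointwise S-equivalent on
overlaps. It has \emph{maximal variation} if a general point of $T$ is
S-equivalent to only finitely many others.

\begin{theoremalpha}\label{T:NAKAI}
Let $k$ have positive characteristic and let $\sL$ be a line bundle on a stack
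$\stX$. Suppose that
\begin{enumerate}
\item $\stX$ is universally closed over $k$;
\item the S-equivalent pairs are the points of a reduced closed substack
  $R\subseteq \stX\times\stX$;
\item $p_1^*\sL\cong p_2^*\sL$ on $R$, so that $\sL$ induces a line bundle
  $\sL_T$ on every family (Lemma~\ref{L:cocycle}); and
\item $(\sL_T^{\dim T})>0$ for every family of maximal variation over an integral
  projective scheme $T$ of positive dimension.
\end{enumerate}
Then $\stX$ has a projective topological moduli space $X$, a power of $\sL$ is
the pull-back of an ample line bundle on $X$, and
$\bigoplus_{n\geq0}\Gamma(\stX,\sL^n)$ is finitely generated. Conversely,
{\upshape(i)--(iv)} hold for the pull-back of any ample line bundle on a
projective topological moduli space.
\end{theoremalpha}

Koll\'ar~\cite{kollar-proj} used the Nakai--Moishezon criterion to prove that
moduli spaces, already known to exist, are projective. Here it also gives
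existence. Sastry and Seshadri~\cite{sastry-seshadri} constructed GIT quotients by
reductive groups along these lines, using Keel's theorem~\cite{keel}. For
$\stX=[Z/G]$, Theorem~\ref{T:NAKAI} gives a projective quotient and finite
generation of invariants for an arbitrary algebraic group~$G$.

\subsection*{Necessity of conditions}
By analogy with~\cite{keel-mori,ahh}, one could hope that existence and
uniqueness of limits is enough. This is false in every characteristic. Say that a
non-empty closed subset $E$ of a projective variety $Y$ is \emph{contractible} if
there is a morphism from $Y$ to a space that identifies the points of $E$ and no
other points.

\begin{theoremalpha}\label{T:CONTRACTIONS}
For every such pair $(Y,E)$ there is an affine scheme $W$ with an action of a
group $G=\Ga^r\rtimes\Gm$ such that
\begin{enumerate}
\item $[W/G]$ is universally closed over $k$ and its S-equivalence is closed; and
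\item $[W/G]$ has a separated topological moduli space if and only if $E$ is
  contractible.
\end{enumerate}
If $E$ is a line in $Y=\PP^2$, then $W$ can be taken to be smooth, and there is
no separated topological moduli space.
\end{theoremalpha}

Any existence criterion must therefore detect the negativity of normal bundles.
This is the role of condition~\ref{TI:metric} in Theorem~\ref{T:MAIN}.

Condition~\ref{TI:generic} is needed in characteristic zero. As
in~\cite[\S2]{kollar-finite}, let $A=k[x,\epsilon]/(\epsilon^2)$. Let $\Ga$ act by
$x\mapsto x+s\epsilon$ and let $\stX=[\Spec A/\Ga]$. The ideal
$(x-x',\epsilon,\epsilon')^2$ defines a proper metric relation whose points are
the S-equivalent pairs. But every invariant function on a non-empty open subset
of $\Spec A$ is constant modulo $\epsilon$, so there is no quotient.

\subsection*{Overview}
In Section~\ref{S:families} we prove a Chow lemma for proper relations. In
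Section~\ref{S:univ-closed} we deduce that universally closed morphisms satisfy
the finiteness theorem and a theorem on formal functions in degree zero.

Section~\ref{S:ideals} contains the main point. Using resultants, we turn a
metric relation into invariant ideals, and by looking at the closed points of the
classes we show that these ideals are positive along the classes. In
Section~\ref{S:main} this positivity lets us build the moduli space by
contractions instead of \'etale gluing, which proves Theorem~\ref{T:MAIN}.
Theorems~\ref{T:NAKAI} and~\ref{T:CONTRACTIONS} are proved in
Sections~\ref{S:projective} and~\ref{S:contractions}.

\subsection*{Acknowledgments}
That an ideal is controlled by its fibers at the closed points of the classes is
the principle behind~\cite[\S1]{rydh}, and it suggested Lemma~\ref{L:nef}.
Replacing a quotient that is not yet known to exist by a complete variety that
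covers it goes back to Seshadri~\cite{seshadri}. The inductive use of Artin's
contraction theorem follows Keel~\cite{keel}, and the use of Frobenius follows
Koll\'ar~\cite{kollar-groups,kollar-finite}, whose theorem on finite equivalence
relations is one of our inputs.


\section{Relations and families}\label{S:families}
In this section $\stR$ is a proper relation on a stack $\stX$. We show that its
classes are covered by a quasi-projective scheme in a proper way.

\subsection{Conventions}
Schemes are separated and of finite type over $k$, except for spectra of rings
that we describe explicitly. A \emph{presentation} is a smooth surjection
$W\to\stX$ with $W$ affine. Closed subsets of a stack are determined by their
points, and each non-empty one contains a closed point.

We write $x\sim x'$ for equivalent points. The classes are closed, and so is the
saturation of any closed subset. The restriction of $\stR$ to a closed substack,
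or to a saturated open substack, is again a proper relation.

By \emph{flattening} we mean the theorem of Raynaud and
Gruson~\cite[Thm.~5.2.2]{raynaud-gruson}: if $G\to Y$ is a morphism of schemes
with $Y$ integral, then the strict transform of $G$ is flat over some blow-up of
$Y$.

\subsection{Families}
\begin{definition}
A \emph{family} over a reduced quasi-projective scheme $T$ consists of a finite
open cover $T=\bigcup T_i$ and morphisms $a_i\colon T_i\to\stX$ such that
$a_i(t)\sim a_j(t)$ for all points $t$ of $T_i\cap T_j$. Its \emph{graph} is the
reduced closed substack $\Gamma\subseteq T\times\stX$ of pairs $(t,x)$ with
$a_i(t)\sim x$. The family is \emph{complete} if $\Gamma\to\stX$ is proper.
\end{definition}

Since $T$ is reduced, $(a_i,a_j)$ factors through $\stR$. Over $T_i$, the map
$\Gamma\to T$ is the reduction of a base change of $p_1$, so it is surjective and
universally closed. The pull-back of a complete family along a proper morphism is
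complete.

A family induces an equivalence relation on the points of $T$, given by a closed
subset $R_T\subseteq T\times T$. If the family is complete, then the projections
$R_T\to T$ are proper, being locally base changes of $\Gamma\to\stX$. The classes
of $T$ are then projective, and the points with finite class form an open subset.
If $T$ is integral and this subset is non-empty, then the family has
\emph{maximal variation}.

\begin{remark}\label{R:families}
We will use the following two observations repeatedly.
\begin{enumerate}
\item\label{RI:proper}
Let $q\colon\stX\to Y$ be a universally closed morphism to a space that is
constant on classes. Then the maps $qa_i$ glue to a morphism $T\to Y$. It is
proper if the family is complete, because $\Gamma\to Y$ is then universally
closed.
\item\label{RI:ample}
Let $T$ be a scheme with a proper relation $R_T$ and let $\sL$ be a line bundle
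that is ample on every class. Let $T'\to T$ be projective with a relatively ample
line bundle $\sM$. Then $\sL^N\otimes\sM$ is ample on the preimages of all classes
for $N\gg0$. Indeed, $p_2^*\sL$ is ample relative to $p_1\colon R_T\to T$
by~\cite[III, 4.7.1]{ega}.
\end{enumerate}
\end{remark}

\subsection{A Chow lemma}
\begin{lemma}\label{L:chow}
Let $V$ be an integral scheme and $v\colon V\to\stX$ a morphism. There is a
complete family $(T,a_i)$, with $T$ integral and $k(T)$ finite over $k(V)$, such
that every $a_i$ is isomorphic to $v$ over $\Spec k(T)$.
\end{lemma}
\begin{proof}
We may assume that $\dim V>0$, and we shrink $V$ whenever it is convenient. Let
$\overline V$ be an integral projective compactification of $V$ and $W\to\stX$ a
presentation. Choose an \'etale surjection $Q\to V\times_\stX W$ with $Q$ affine.
Factor $Q\to\overline V\times W$ as a dense open immersion $Q\subseteq G$ followed
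by a projective morphism. After flattening and normalizing we may assume that
$\overline V$ is normal and $G\to\overline V$ is flat. Let
$Y\subseteq\overline V$ be its open image.

By flatness, $Q\times_VQ$ is dense in $G\times_YG$. The two maps
$Q\times_VQ\to\stX$ are isomorphic and $\stR$ is closed. Hence $G\to\stX$ sends
each fiber of $G\to Y$ into a single class. Let
$\stG\subseteq\overline V\times\stX$ be the closure of the image of $(\id,v)$.
Since $W\to\stX$ is universally open, the preimage of $\stG$ in
$\overline V\times W$ is the closure of the image of $Q$, which is the image of
$G$. So $\stG$ is the image of $G$. It lies in $Y\times\stX$ and is proper over
$\stX$.

Let $\gamma$ be a point of $G$ with image $y$, and let $e=\dim_\gamma G_y$. Choose
an irreducible component $G'$ through $\gamma$ of dimension $\dim Y+e$. Cut an
affine neighborhood of $\gamma$ in $G'$ by $e$ general hypersurfaces through
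$\gamma$. Near $\gamma$, the result meets $G_y$ in dimension zero and
$G'\smallsetminus Q$ in dimension less than $\dim Y$, whereas its components have
dimension at least $\dim Y$. We obtain an integral subscheme $S\subseteq G$
through $\gamma$ that meets $Q$ and is quasi-finite and dominant over $Y$. As $Y$
is normal, $S\to Y$ is open. Thus the images of finitely many such $S_j$ cover
$Y$.

Let $T$ be the normalization of $Y$ in a finite normal extension of $k(Y)$ that
contains all $k(S_j)$. By Zariski's main theorem, the normalization of $S_j$ in
$k(T)$ is an open subscheme of $T$. The automorphisms of $k(T)/k(Y)$ act
transitively on the fibers of $T\to Y$, so the translates $T_i$ of these open
subschemes cover $T$. Each $T_i$ has a $Y$-morphism to $G$ that sends the generic
point into $Q$. The compositions $a_i\colon T_i\to G\to\stX$ form a family and are
generically isomorphic to $v$. The graph is the image of
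$T\times_Y\stG\times_\stX\stR$, which is universally closed over $\stX$. So the
family is complete.
\end{proof}

\begin{lemma}\label{L:slice}
Every complete family over an integral scheme $T$ restricts to a family of
maximal variation on some integral closed subscheme that meets every class of
$T$.
\end{lemma}
\begin{proof}
Let $T'$ be a minimal closed subset that meets every class. It is irreducible
because $T$ is irreducible and saturations of closed subsets are closed. If all
classes of $T'$ had positive dimension, then a hyperplane section of $T'$ would
meet them all.
\end{proof}

In Lemma~\ref{L:chow}, the image of the graph in $\stX$ is closed, so it contains
$v(V)$. Applying both lemmas to the components of a presentation, we get finitely
many integral complete families of maximal variation that together meet every
class of $\stX$.


\section{Universally closed morphisms}\label{S:univ-closed}
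A universally closed morphism $q\colon\stX\to Y$ to a space defines the proper
relation $\stX\times_Y\stX$. In this section we use its complete families to
study functions on $\stX$.

\subsection{Coherence}
\begin{proposition}\label{P:coherence}
Let $q\colon\stX\to Y$ be a universally closed morphism from a stack to a space.
If $\sF$ is coherent, then so is $q_*\sF$.
\end{proposition}
\begin{proof}
We may assume that $Y=\Spec A$. We use noetherian induction on the support of
$\sF$. Filtering by the powers of the ideal of the reduced support, we may assume
that $\stX$ is reduced and equal to this support. Apply Lemma~\ref{L:chow} to an
integral open subscheme of a presentation. We get an integral proper $A$-scheme
$T$ and maps $a_i\colon T_i\to\stX$ that all restrict to the same flat morphism
$a\colon\Spec k(T)\to\stX$.

The kernel $\sF'$ of $\sF\to a_*a^*\sF$ has smaller support, so
$\Gamma(\stX,\sF')$ is a finite $A$-module. Choose a coherent $\sO_T$-submodule
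$\sM$ of the constant sheaf $a^*\sF$ whose restriction to each $T_i$ contains the
image of $a_i^*\sF$. Then $\Gamma(\stX,\sF)/\Gamma(\stX,\sF')$ embeds into the
finite $A$-module $\Gamma(T,\sM)$.
\end{proof}

The next lemma reduces the descent of morphisms to the descent of functions.

\begin{lemma}\label{L:graph}
Let $q\colon\stP\to S$ and $g\colon\stP\to X$ be morphisms from a stack to spaces.
Suppose that $q$ is universally closed and that $g$ is constant on the points of
each fiber of $q$.
\begin{enumerate}
\item The schematic image $S'$ of $(q,g)$ is finite over $S$, and
  $\sO_{S'}\subseteq q_*\sO_\stP$.
\item Let $\stP'\subseteq\stP$ be a closed substack. If the image of $\sO_{S'}$ in
  $q_*\sO_{\stP'}$ is contained in the image of $\sO_S$, then $g|_{\stP'}$ factors
  through the schematic image of $\stP'$ in $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
As $X$ is separated, $(q,g)$ is universally closed. So $\stP\to S'$ is surjective,
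and $S'\to S$ is proper and injective on points. This gives (i). In (ii), the
schematic image of $\stP'$ in $S'$ maps isomorphically to its schematic image
in~$S$.
\end{proof}

\begin{corollary}\label{C:stein}
Let $q\colon\stX\to Y$ be a universally closed morphism to a space such that each
non-empty fiber over a point has a unique closed point. Then
$\pi\colon\stX\to X=\Spec_Yq_*\sO_\stX$ is a separated topological moduli space.
It is initial among maps to spaces.
\end{corollary}
\begin{proof}
By Proposition~\ref{P:coherence}, $X$ is finite over $Y$. So $\pi$ is universally
closed and dominant, hence surjective. Points of a space are closed, so every
morphism to a space is constant on the fibers of $q$. In particular $\pi$ and $q$
have the same fibers. The last claim follows from Lemma~\ref{L:graph} applied to
$\pi$.
\end{proof}

\subsection{Formal functions}
To handle nilpotents we need a thickened version of Lemma~\ref{L:chow}.

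\begin{lemma}\label{L:thick}
Let $\stX\to\Spec A$ be universally closed, with $A$ of finite type over $k$. There
are an artinian scheme $\eta$, a projective $A$-scheme $Z$, and schematically
dominant $A$-morphisms $a\colon\eta\to\stX$ and $\eta\to Z$, such that $a$ extends
to $A$-morphisms $a_i\colon Z_i\to\stX$ on the members of an open cover of $Z$.
Elements of $A$ that are non-zero divisors on $\sO_\stX$ are units on $\eta$.
\end{lemma}
\begin{proof}
Let $W\to\stX$ be a presentation. For $r\gg0$, the spectra of the rings
$B=\sO_{W,w}/\mathfrak{m}_w^r$, where $w$ runs through the associated points, are
together schematically dominant over $W$, and hence over $\stX$. This remains true
after faithfully flat extensions of the $B$. We treat each $w$ separately and take
the disjoint union.

Apply Lemma~\ref{L:chow} to the closure of $w$. We get an integral closed
subscheme $T\subseteq\PP^N_A$ whose function field $K$ is finite over $\kappa(w)$,
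and $A$-morphisms $T_i=\Spec B_i\to\stX$ on an affine cover. Choose a finite flat
local $B$-algebra $B'$ with residue field $K$ and let $\eta=\Spec B'$. The maps
$T_i\to\stX$ and $\eta\to\stX$ are isomorphic over $K$. Algebraic stacks respect
push-outs of a thickening along an affine morphism~\cite[Tag 07WN]{stacks}, so
these maps glue to $\Spec(B_i\times_KB')\to\stX$. This morphism is defined over a
finitely generated $A$-subalgebra $C_i\subseteq B_i\times_KB'$. Embed $\Spec C_i$
as a closed subscheme of $\AA^{N_i}_A$.

Lift $\Spec K\to\PP^N_A$ to $\eta$, and let $Z$ be the schematic image of $\eta$
in the product over $A$ of $\PP^N_A$ and all the $\PP^{N_i}_A$. Let $Z_i$ be the
preimage of $\AA^{N_i}_A$. It maps to $\Spec C_i$ and hence to $\stX$. The map
$\Spec K\to\PP^{N_i}_A$ extends to $T_i\to\AA^{N_i}_A$. Therefore $Z_i$ contains
the preimage of $T_i$ under $Z_\red\to T$, and the $Z_i$ cover $Z$.
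\end{proof}

\begin{proposition}\label{P:formal}
Let $\stX\to\Spec A$ be universally closed, with $A$ of finite type over $k$. Let
$\stR\subseteq\stX\times_A\stX$ be a closed substack containing the diagonal. Let
$t\in A$ be a non-zero divisor on $\sO_\stX$ and $\sO_\stR$, and let a subscript
$(n)$ denote the zero locus of $t^n$. There is an integer $c$ such that, for all
$n$, every $\stR_{(n+c)}$-invariant function on $\stX_{(n+c)}$ agrees on
$\stX_{(n)}$ with an $\stR$-invariant function on $\stX$.
\end{proposition}
\begin{proof}
Take $\eta$, $Z$ and $a_i$ as in Lemma~\ref{L:thick}. Let $\stP$ be the schematic
image of $\eta$ in $Z\times_A\stX$, with projections $z\colon\stP\to Z$ and
$u\colon\stP\to\stX$. Then $u$ is proper and representable, and
$\sO_\stX\subseteq u_*\sO_\stP$. Let $\sQ=u_*\sO_\stP/\sO_\stX$. The maps
$(a_i,a_j)$ and $(a_iz,u)$ factor through $\stR$, since they do so on $\eta$. The
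element $t$ is a non-zero divisor on $\sO_Z$ and $\sO_\stP$.

By Proposition~\ref{P:coherence}, the maps
\[
\Gamma(\sO_\stP)\to\Gamma(\sQ)\quad\text{and}\quad
\partial=p_1^*-p_2^*\colon\Gamma(\sO_\stX)\to\Gamma(\sO_\stR)
\]
are homomorphisms of finite $A$-modules. Choose $e$ such that $t^e$ kills the
$t$-power torsion in their cokernels, in $H^1(Z,\sO_Z)$ and in $\sQ$. We show that
$c=5e$ works. Let $m=n+5e$ and let $\varphi$ be an invariant function on
$\stX_{(m)}$.

The functions $a_i^*\varphi$ glue to a function on $Z_{(m)}$ whose pull-back to
$\stP_{(m)}$ is $u^*\varphi$. The obstruction to lifting it to $Z$ is a $t$-power
torsion class in $H^1(Z,\sO_Z)$, and restricting to $Z_{(m-e)}$ multiplies this
class by $t^e$. Hence there is a function $\psi$ on $\stP$ that agrees with
$u^*\varphi$ on $\stP_{(m-e)}$.

The image of $\psi$ in $\sQ$ is a section of $t^{m-e}\sQ$. As $t^e\sQ$ has no
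$t$-torsion, this image lies in $t^{m-2e}\Gamma(\sQ)$. So it is the image of
$t^{m-3e}\psi'$ for some function $\psi'$ on $\stP$. Then
$\chi=\psi-t^{m-3e}\psi'$ is a function on $\stX$. Its difference with a local lift
of $\varphi$ lies in
\[
\sO_\stX\cap t^{m-3e}u_*\sO_\stP\subseteq t^{m-4e}\sO_\stX.
\]
It follows that $\partial\chi\in t^{m-4e}\Gamma(\sO_\stR)$. Thus
$\partial\chi=t^{n}\partial\chi'$ for some function $\chi'$ on $\stX$, and
$\chi-t^n\chi'$ is the required function.
\end{proof}

\subsection{Gluing along a modification}
\begin{lemma}\label{L:gluing}
Let $\sI\subseteq\sO_\stX$ be an ideal and put $\stX_m=V(\sI^m)$. Let
$\rho\colon\stXt\to\stX$ be proper, representable and an isomorphism over
$\stU=\stX\smallsetminus\stX_1$. For every $r$ there is an $s\geq r$ with the
following property. If two morphisms $\stXt\to X$ and $\stX_s\to X$ to a space
agree on $\rho^{-1}(\stX_s)$, then there is a morphism $\stX\to X$ that agrees with
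them on $\stXt$ and on $\stX_r$.
\end{lemma}
\begin{proof}
By the Artin--Rees lemma we may increase $r$ so that $\stU\amalg\stX_r\to\stX$ is
schematically dominant. The morphism is then unique, also after smooth base
change. By descent we may assume that $\stX=\Spec A$, with $\sI$ given by
$I\subseteq A$.

The module $\bigoplus_s\Gamma(I^s\sO_{\stXt})$ is finite over the Rees
algebra~\cite[III, 3.3.2]{ega}, and a power of $I$ kills the cokernel of
$A\to\Gamma(\sO_{\stXt})$. So for $s\gg0$, the module $\Gamma(I^s\sO_{\stXt})$ is
contained in the image of $I^r$. Suppose that a function $\widetilde\varphi$ on
$\stXt$ and an element $\varphi\in A$ agree on $\rho^{-1}(\stX_s)$. Then
$\widetilde\varphi=\rho^*(\varphi+\chi)$ for some $\chi\in I^r$. We conclude by
Lemma~\ref{L:graph} with $\stP=\stXt\amalg\stX_s$ and
$\stP'=\stXt\amalg\stX_r$.
\end{proof}


\section{Invariant ideals}\label{S:ideals}
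Let $\stR$ be a proper relation on $\stX$. In this section we show that the metric
condition implies the following property, which is what is needed to contract the
classes.

\begin{definition}
We say that $\stR$ is \emph{negative} if for every integral complete family $T$ of
maximal variation there are a projective birational morphism $T'\to T$, with $T'$
integral, and an effective Cartier divisor $D$ on $T'$ such that $\sO(-D)$ is ample
on every class of $T'$.
\end{definition}

We recall some facts on integral closure~\cite{huneke-swanson}. The integral
closure of an ideal commutes with smooth base change, so it is defined on stacks.
Two ideals have the same integral closure if and only if they have the same order
along every arc, as one sees on a normalized blow-up. They then generate the same
ideal in every valuation ring that maps to the stack. An invertible ideal on a
normal stack is integrally closed.

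We call an ideal $\sI\subseteq\sO_\stX$ \emph{invariant} if
$\ord_a\sI=\ord_b\sI$ for all arcs $a\sim b$.

\subsection{Construction of invariant ideals}
\begin{lemma}\label{L:resultant}
Suppose that $\stR$ is metric and let $(H,a_i)$ be an integral complete family.
There is an invariant ideal whose zero locus is the union of the classes met by
$H$.
\end{lemma}
\begin{proof}
Since $\stR$ is metric, the integral closures of the ideals
$(a_i\times\id)^{-1}\sI_\stR$ agree on overlaps. They glue to an ideal $\sJ$ on
$H\times\stX$ whose zero locus is the graph $\Gamma$. Let $\overline H$ be an
integral projective compactification of $H$, of dimension $r$. By completeness,
$\Gamma$ is closed in $\overline H\times\stX$, so we can extend $\sJ$ by the unit
ideal. The metric condition also gives:
\begin{equation}\label{E:same-closure}
\text{the two pull-backs of $\sJ$ to $\overline H\times\stR$ have the same
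integral closure.}
\end{equation}

Choose $d>0$ such that $\sJ(d)$ is generated by its push-forward
$\mathcal{E}\subseteq M\otimes\sO_\stX$, where $M=H^0(\overline H,\sO(d))$. Let
$\Res$ be the Chow form of $\overline H$ for $\sO(d)$. This is a polynomial on
$M^{r+1}$ that vanishes, over any algebraically closed field, exactly on the tuples
with a common zero on $\overline H$. On a presentation, choose generators $e_j$ of
$\mathcal{E}$, take variables $u_{ij}$, and let $\sI$ be the ideal generated by the
coefficients of
\[
\Res(g_0,\dots,g_r),\qquad g_i=\textstyle\sum_ju_{ij}e_j,
\]
viewed as a polynomial in the $u_{ij}$. A change of generators amounts to a linear
substitution of the variables. So $\sI$ does not depend on the generators and
descends to $\stX$. A linear system on $\overline H$ has a base point if and only
if any $r+1$ of its members have a common zero. Hence $V(\sI)$ is the image of
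$\Gamma$.

It remains to prove that $\sI$ is invariant. Let $a\sim b$ be arcs, and lift them
to the presentation. Let $g_i$ now denote the pull-backs of the forms above along
$a$. Let $g_i'$ denote their pull-backs along $b$, written with a second set of
variables $u_{ij}'$. If $v$ is the Gauss extension of the $t$-adic valuation, then
\[
\ord_a\sI=v\bigl(\Res(g_0,\dots,g_r)\bigr),\qquad
\ord_b\sI=v\bigl(\Res(g'_0,\dots,g'_r)\bigr).
\]
As $V(\sI)$ is saturated, either both numbers are infinite, or both linear systems
are free from base points over $k((t))$. In the second case it is enough to show,
for each $i$, that the polynomial
\[
P(g)=\Res(g'_0,\dots,g'_{i-1},g,g_{i+1},\dots,g_r)
\]
satisfies $v(P(g_i))=v(P(g'_i))$.

Let $\Omega$ be an algebraic closure of the field generated over $k((t))$ by the
variables with first index different from $i$. The $r$ fixed arguments of $P$ are
independent generic members of linear systems without base points. So they have
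finitely many common zeros $h_1,\dots,h_l\in\overline H(\Omega)$. The zero set of
$P$ is the union of the hyperplanes $g(h_\nu)=0$, whence
\[
P(g)=c\prod_\nu g(h_\nu)^{m_\nu},\qquad c\in\Omega^\times.
\]
Extend $v$ to $\Omega$, and then by the Gauss rule to the remaining variables. Each
$h_\nu$ extends to the valuation ring of $\Omega$, and we evaluate forms using a
trivialization of $\sO(d)$ over this ring. Then
$v(g_i(h_\nu))=\min_jv\bigl((a^*e_j)(h_\nu)\bigr)$ is the valuation of the ideal
$(h_\nu,a)^{-1}\sJ$. Likewise $v(g_i'(h_\nu))$ is the valuation of
$(h_\nu,b)^{-1}\sJ$. The two are equal by~\eqref{E:same-closure}.
\end{proof}

\subsection{Positivity}
The following lemma is where the closed points of the classes enter.

\begin{lemma}\label{L:nef}
Suppose that every class contains only finitely many closed points. Let $\sI$ be an
invariant ideal and $(T,a_i)$ an integral family. Let $D$ be an effective Cartier
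divisor on $T$ such that $a_i^{-1}\sI\cdot\sO_{T_i}=\sO_{T_i}(-D)$ for all $i$. Then
$(D\cdot C)\leq0$ for every proper integral curve $C$ contained in a class of $T$.
\end{lemma}
\begin{proof}
Let $\stG\subseteq\Gamma$ be the reduced closure of the image of $(\id,a_1)$, where
$T_1\neq\emptyset$, and let $\stG'$ be its normalization. The pull-back of $D$ to
$\stG'$ is a Cartier divisor. If $(\tau,b)$ is an arc of $\stG$, then
$b\sim a_i\tau$ for some $i$, so $\ord_b\sI=\ord_\tau\sO(-D)$. Thus
$\sI\sO_{\stG'}$ and $\sO_{\stG'}(-D)$ have the same integral closure. By normality,
$\sI\sO_{\stG'}=\mathcal{K}\cdot\sO_{\stG'}(-D)$ for an ideal $\mathcal{K}$. Through
every point there is an arc that is not contained in $D$, and $\mathcal{K}$ has
order zero along it. So $\mathcal{K}$ is the unit ideal, and we have a surjection
\begin{equation}\label{E:surjection}
\mathrm{pr}_\stX^*\sI\twoheadrightarrow\mathrm{pr}_T^*\sO(-D)
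\quad\text{on $\stG'$}.
\end{equation}

The map $\stG\to T$ is closed and dominant, hence surjective. For a point $c$ of
$C$, the fiber $\stG_c$ is therefore a non-empty closed subset of one fixed class
of $\stX$. It contains one of the finitely many closed points of that class. For
each such point $x$, the set of $c$ with $(c,x)\in\stG$ is closed. So
$C\times\{x\}\to T\times\stX$ factors through $\stG$ for some $x$. It lifts to
$\stG'$ after a finite surjection $C'\to C$ of integral curves. On $C'$, the source
of~\eqref{E:surjection} is the trivial bundle $x^*\sI\otimes\sO_{C'}$. Thus
$\sO(-D)|_{C'}$ is globally generated.
\end{proof}

\begin{proposition}\label{P:negative}
A proper metric relation with finitely many closed points in each class is
negative.
\end{proposition}
\begin{proof}
Let $(T,a_i)$ be an integral complete family of maximal variation, and let $H$ be a
hyperplane section of $T$. Over the open set of points with finite class, the
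projections of $R_T$ are finite. So the saturation of $H$ is not all of $T$. Apply
Lemma~\ref{L:resultant} to the components of $H$ and let $\sI$ be the product of
the resulting ideals. Then the ideals $a_i^{-1}\sI\cdot\sO_{T_i}$ are non-zero and
vanish on the points of $H$.

Extend these ideals to $T$, and let $T'$ be the normalized blow-up of their
product, with exceptional divisor $F$. On $T'$ the ideals are invertible. On
overlaps they have the same integral closure, so they are equal. They thus define
an effective Cartier divisor $D_0$ whose support contains the preimage of $H$. By
Lemma~\ref{L:nef}, $-D_0$ is nef on every class.

For $N\gg0$ the divisor $A=NH-F$ on $T'$ is ample, and for $m\gg N$ the divisor
$D=mD_0-A$ is effective. On each class, $-D=A-mD_0$ is the sum of an ample and a nef
divisor, hence ample.
\end{proof}


\section{Proof of the main theorem}\label{S:main}
In this section we construct quotients by negative relations and deduce
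Theorem~\ref{T:MAIN}.

\subsection{Existence of quotients}
We use Artin's theorem on contractions in the following form.

\begin{theorem}[Artin]\label{T:artin}
Let $Y$ be a space, $E\subseteq Y$ an effective Cartier divisor and
$f\colon E\to B$ a proper morphism of spaces. Suppose that $\sO_E(-E)$ is $f$-ample
and that $R^1f_*\sO_E(-jE)=0$ for all $j\geq1$. Then there are a space $X$,
containing $B$ as a closed subspace, and a proper morphism $Y\to X$ that extends $f$
and induces an isomorphism $Y\smallsetminus E\to X\smallsetminus B$.
\end{theorem}

When $f_*\sO_E=\sO_B$ this is~\cite[Thms.~3.1 and 6.2]{artin}, as used in the proof
of~\cite[Prop.~1.6]{keel}. The general case follows by Stein factorization and
pinching~\cite[Thm.~6.1]{artin}. The result is separated because $Y\amalg B\to X$ is
proper and surjective.

\begin{theorem}\label{T:quotient}
A proper relation that is negative and has generic quotients has a quotient.
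\end{theorem}
\begin{proof}
A complete family in a closed substack, with graph $\Gamma$, is also complete in
$\stX$, since its graph in $\stX$ is the image of $\Gamma\times_\stX\stR$. So the
hypotheses pass to closed substacks. By noetherian induction we may assume that
every closed substack with support smaller than $\stX$ has a quotient.

Choose a non-empty saturated open substack $\stU$ with a quotient
$g\colon\stU\to V$. We may assume that $g$ is surjective and that $V$ is an
irreducible affine scheme. We will freely replace $V$ by a dense open subscheme and
$\stU$ by its preimage.

\smallskip\noindent\emph{Step 1: a partial compactification of $V_\red$.}
By generic flatness and flattening, applied on a presentation, there is an integral
projective compactification $\overline Y$ of $V_\red$ such that the closure $\stG$
of $\stU_\red$ in $\stX\times\overline Y$ is flat over $\overline Y$. Let $Y_0$ be
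its open image. We claim that
\begin{itemize}
\item[(a)] each fiber of $\stG\to Y_0$ maps into a single class; and
\item[(b)] $\stG\to\stX$ is proper and $\stG\to Y_0$ is universally closed.
\end{itemize}
Indeed, (a) holds because $\stU\times_V\stU$ is dense in $\stG\times_{Y_0}\stG$. It
follows that $(\stG\times_{Y_0}\stG)_\red$ is a closed substack of
$\stG\times_\stX\stR\times_\stX\stG$, and so is universally closed over $\stG$. Now
(b) follows by flat descent.

By (a) and (b), the image of $\stG\times_\stX\stR\times_\stX\stG$ is a proper
relation on $Y_0$. The part of $\stG$ over $\stU$ is the graph of $g$. So is the
part over $V$, by (a) and because $\stU$ is saturated. In particular, each point of
$V$ is a class of $Y_0$ by itself. All of this remains true if we shrink $V$, or
replace $Y_0$ by a blow-up and $\stG$ by the new closure of $\stU$. Flatness will
not be used again.

\smallskip\noindent\emph{Step 2: a negative divisor.}
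Apply Lemmas~\ref{L:chow} and~\ref{L:slice} to the relation
$\stG\times_{Y_0}\stG$. We get an integral quasi-projective scheme $T$ and a proper,
surjective, generically finite morphism $T\to Y_0$ that lifts to $\stG$ locally on
$T$. The lifts make $T$ a family in $\stX$ whose classes are the preimages of the
classes of $Y_0$. It is complete, as its graph is the image of
$T\times_{Y_0}\stG\times_\stX\stR$, and it has maximal variation. By negativity we
may assume that $T$ has an effective Cartier divisor $D_T$ with $-D_T$ ample on
classes.

By flattening, blow up $Y_0$ so that the strict transform of $T$ is finite and flat
over it. This strict transform is a blow-up of $T$, say with exceptional divisor
$F$. By Remark~\ref{R:families}\ref{RI:ample}, the divisor $-ND_T-F$ is ample on
classes for $N\gg0$. Let $D$ be the norm of $ND_T+F$. Norms commute with base change
and preserve ampleness~\cite[II, 6.6.1]{ega}. So $D$ is an effective Cartier divisor
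on the new $Y_0$, and $-D$ is ample on classes.

\smallskip\noindent\emph{Step 3: restoring the nilpotents.}
Embed $Y_0$ in $\PP^M$, and shrink $V$ so that it is affine and
$V_\red\subseteq\AA^M$. Lifts of the coordinates, together with generators of the
nilradical, give an immersion $V\to\PP^{M'}$ that extends
$V_\red\subseteq\PP^M\subseteq\PP^{M'}$. Let $Y$ be the schematic closure of $V$ in
an open subset of $\PP^{M'}$ in which $Y_0$ is closed. Then $Y_\red=Y_0$.

Replace $D$ by $ND+H$, where $H$ is an effective Cartier divisor containing
$Y_0\smallsetminus V$ and $N\gg0$. Shrink $V$ to the complement of $D$, and blow up
$Y$ along the closed subscheme $D$. This does not change $Y_\red$. Now
$V=Y\smallsetminus E$ for an effective Cartier divisor $E$ with $-E$ ample on
classes.

Let $\stXt\subseteq\stX\times Y$ be the schematic closure of $\stU$, with
projections $\rho\colon\stXt\to\stX$ and $q\colon\stXt\to Y$. By Step~1, $\rho$ is
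proper and an isomorphism over $\stU$, the map $q$ is universally closed, and
$q^{-1}(V)=\stU$. Let $\stRt\subseteq\stXt\times_Y\stXt$ be the schematic closure of
$\stR|_\stU$. It contains the diagonal and maps to $\stR$.

By Proposition~\ref{P:coherence}, the $\stRt$-invariant sections of
$q_*\sO_{\stXt}$ form a finite $\sO_Y$-algebra. We replace $Y$ by its spectrum, and
$V$, $E$ and the classes by their preimages. Then $q$ is surjective, $\stU\to V$ is
still a quotient, and $\sO_Y$ is the sheaf of invariant functions. A local equation
$t$ of $E$ is a non-zero divisor on $\stXt$ and on $\stRt$. So if $t^n\varphi$ is
invariant, then so is $\varphi$. This shows that $nE$ is the schematic image of
$q^{-1}(nE)$.

\smallskip\noindent\emph{Step 4: the map on the boundary.}
Let $\sI$ be the ideal of the reduced complement of $\stU$, and let
$\stX_m=V(\sI^m)$. By induction there are quotients $\pi_m\colon\stX_m\to B_m$. We
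claim that for given $n$ and all $m\gg0$, the restriction of $\pi_m\rho$ to
$q^{-1}(nE)$ factors through a morphism
\[
f\colon nE\to B_m.
\]
Cover $Y$ by finitely many affine open subschemes on which $E$ is principal, and
choose $c$ as in Proposition~\ref{P:formal} for all of them. For $m\gg0$, the map
$\pi_m\rho$ is defined on $\stP=q^{-1}((n+c)E)$. It is invariant under the
restriction of $\stRt$, and it is constant on the fibers of $q$ by (a). The algebra
$\sO_{S'}$ of Lemma~\ref{L:graph} therefore consists of invariant functions on
$\stP$. By Proposition~\ref{P:formal}, their restrictions to $\stP'=q^{-1}(nE)$ come
from $\sO_Y$. The claim now follows from Lemma~\ref{L:graph}.

The morphism $f$ is proper, since $q^{-1}(nE)\to B_m$ is universally closed. Its
non-empty fibers are the classes of $E$. Hence $\sO(-E)$ is $f$-ample, and there is
an $n_0$ such that
\[
R^1f_*\sO_E(-jE)=0\quad\text{for all $j\geq n_0$}.
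\]
We can take $n_0$ independent of $n$ and $m$. Indeed, two choices $f$ and $f'$ have
the same fibers on $E$, so the image of $(f,f')|_E$ is finite over both targets, and
the vanishing for $f$ is equivalent to the vanishing for $f'$.

\smallskip\noindent\emph{Step 5: contraction and gluing.}
Since $\stU$ is saturated, the Artin--Rees lemma gives an $r\geq 1$ such that
$\stR|_\stU\amalg\stR|_{\stX_r}\to\stR$ is schematically dominant. Choose $s$ as in
Lemma~\ref{L:gluing}. Choose $n\geq n_0$ with
$\rho^{-1}(\stX_s)\subseteq q^{-1}(nE)$. Finally choose $m\geq s$ and $f$ as in
Step~4.

For $j\geq1$, the sheaf $\sO_{nE}(-jnE)$ is filtered by sheaves $\sO_E(-iE)$ with
$i\geq n_0$. So Theorem~\ref{T:artin} applies to $nE$. It gives a proper morphism
$Y\to X$ extending $f$, with $X\smallsetminus B_m\cong V$. The maps
\[
\stXt\to Y\to X\quad\text{and}\quad\stX_s\to B_m\to X
\]
agree on $\rho^{-1}(\stX_s)$. By Lemma~\ref{L:gluing} there is a morphism
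$\pi\colon\stX\to X$ that agrees with them on $\stXt$ and $\stX_r$. By the choice of
$r$, we have $\pi p_1=\pi p_2$. The non-empty fibers of $\pi$ over $V$ and over $B_m$
are the classes. Lastly, $\pi$ is universally closed, because $\stXt\amalg\stX_r$
surjects onto $\stX$ and is universally closed over $X$.
\end{proof}

\subsection{Generic quotients in positive characteristic}
Let $k$ have characteristic $p>0$ and let $Z\to Z^{(e)}$ denote the $e$th relative
Frobenius. We use three known facts.
\begin{itemize}
\item A set-theoretic equivalence relation with finite projections on a reduced
  scheme $U$ has a quotient $U\to V$, which is a finite
  morphism~\cite[Thm.~6]{kollar-finite}.
\item If $Z\to W$ is a finite universal homeomorphism, then $Z\to Z^{(e)}$ factors
  through it for $e\gg0$~\cite[Prop.~6.6]{kollar-groups}.
\item Two morphisms of spaces that agree on points agree after composition with a
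  high Frobenius of the target~\cite[Lem.~2.1]{keel}.
\end{itemize}

\begin{proposition}\label{P:generic}
In positive characteristic, every proper relation has generic quotients.
\end{proposition}
\begin{proof}
It is enough to find a non-empty saturated open substack of $\stX\neq\emptyset$ that
has a quotient. Choose a minimal collection $T^1,\dots,T^l$ of integral complete
families of maximal variation that together meet every class. Remove from $\stX$ the
classes that are met by $T^2,\dots,T^l$ and those that meet $T^1$ in an infinite
set. What remains is a saturated open substack $\stU$. It is non-empty because $T^1$
is irreducible and the collection is minimal.

Let $U\subseteq T^1$ be the corresponding open subscheme and
$\Gamma\subseteq U\times\stU$ its graph. The relation on $U$ is finite, so it has a
quotient $U\to V$. The reduced image $\Gamma'$ of $\Gamma$ in $V\times\stU$ is proper
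over $\stU$ and bijective on points. Let $W\to\stU$ be a presentation. Then
$\Gamma'\times_\stU W\to W$ is a finite universal homeomorphism, so for $e\gg0$ we get
a morphism $W\to V^{(e)}$. Its two pull-backs to the preimage of $\stR$ in
$W\times W$ agree on points, so they agree after increasing $e$. As $\stR$ contains
the diagonal, the morphism descends to an invariant morphism $\stU\to V^{(e)}$. Its
fibers are the classes. It is universally closed since $\Gamma\to U\to V^{(e)}$ is
universally closed and $\Gamma\to\stU$ is surjective.
\end{proof}

Propositions~\ref{P:negative} and~\ref{P:generic} and Theorem~\ref{T:quotient} give
the following generalization of the main theorem.

\begin{corollary}\label{C:finite-classes}
A proper metric relation with finitely many closed points in each class has a
quotient if and only if it has generic quotients. In positive characteristic it
always has a quotient.\qed
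\end{corollary}

\subsection{S-equivalence}
\begin{lemma}\label{L:S-equiv}
If S-equivalence is closed, then it is an equivalence relation and each class has
exactly one closed point.
\end{lemma}
\begin{proof}
Let $x_1$ and $x_2$ be closed points in the closure of a point $x$. Then $(x_1,x_2)$
lies in the closure of $(x,x)$, so $x_1$ and $x_2$ are S-equivalent and hence equal.
Thus each point specializes to a unique closed point, and two points are
S-equivalent exactly when these closed points agree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:MAIN}]
Statement (1) is Proposition~\ref{P:generic}, and (3) is clear. For (2), note that
$\delta(a,b)\geq n$ if and only if $a$ and $b$ are equivalent over $k[t]/(t^n)$. If
$\stR$ is an equivalence relation on $k[t]/(t^n)$-valued points, this condition is
unchanged when $a$ and $b$ are replaced by equivalent arcs.

If $\pi\colon\stX\to X$ is a separated topological moduli space, then the points of
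$\stR=\stX\times_X\stX$ are the S-equivalent pairs. This relation is proper, it is
metric by (2), and $\pi$ restricts to a quotient on every closed substack.
Conversely, suppose that (i)--(iii) hold. By Lemma~\ref{L:S-equiv} and
Corollary~\ref{C:finite-classes} there is a quotient, and Corollary~\ref{C:stein}
turns it into a separated topological moduli space.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:SCHEMATIC}]
Given (i), take $\stR=\stX\times_X\stX$. Given (ii), the classes of $\stR$ are closed
and each has one closed point, so they are the S-equivalence classes.
Theorem~\ref{T:MAIN} gives a separated topological moduli space. It is proper because
$\stX$ is universally closed.
\end{proof}


\section{Projective moduli spaces}\label{S:projective}
In this section we prove Theorem~\ref{T:NAKAI}. We assume that S-equivalence is
closed and let $R\subseteq\stX\times\stX$ be the corresponding reduced substack.

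\subsection{Descent of vector bundles}
\begin{lemma}\label{L:cocycle}
Let $\sF$ be a vector bundle on $\stX$ with $p_1^*\sF\cong p_2^*\sF$ on $R$. There is
a unique isomorphism $\sigma\colon p_1^*\sF\to p_2^*\sF$ that is the identity along
the diagonal $\stX_\red\to R$. It satisfies the cocycle condition on
$(R\times_\stX R)_\red$. For every family $(T,a_i)$, it glues the $a_i^*\sF$ to a
vector bundle $\sF_T$ that is trivial on each reduced class of $T$.
\end{lemma}
\begin{proof}
Any isomorphism can be normalized by composing with an automorphism pulled back from
$\stX_\red$. Let $C$ be a reduced class with closed point $x$. Restricting $\sigma$ to
$C\times\{x\}$ shows that $\sF|_C$ is trivial. The stacks $C^2$ and $C^3$ are reduced
and have a unique closed point, so all functions on them are constant. Uniqueness and
the cocycle condition can thus be checked at $(x,x)$ and $(x,x,x)$, where they are
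clear. On the class of $T$ that corresponds to $C$, the isomorphisms
$(a_i,x)^*\sigma$ glue to a trivialization of $\sF_T$.
\end{proof}

The descent criterion~\cite[Thm.~B]{rydh} fails for stabilizers that are not linearly
reductive. The following substitute holds for all stabilizers.

\begin{proposition}\label{P:descent}
Let $k$ have positive characteristic and let $\pi\colon\stX\to X$ be a separated
topological moduli space. Let $\sF$ be a vector bundle with $p_1^*\sF\cong p_2^*\sF$
on $R$. Then some Frobenius pull-back of $\sF$ is the pull-back of a vector bundle on
$X$.
\end{proposition}
\begin{proof}
Vector bundles on perfect schemes satisfy descent for the
$v$-topology~\cite[Thm.~4.1]{bhatt-scholze}. Thus, after sufficiently many Frobenius
pull-backs, vector bundles and their homomorphisms descend along a proper surjection
$S'\to S$ of schemes, with descent data given on the reduced fiber products. By smooth
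descent the same holds for representable proper surjections of stacks.

Choose a complete family $T$ for $\stX\times_X\stX$ that meets every class. Then
$T\to X$ is proper and surjective, and $\sigma$ is a descent datum on $\sF_T$. After
replacing $\sF$ by a Frobenius pull-back, $\sF_T$ descends to a vector bundle $\sM$ on
$X$. On the graph $\Gamma$, the isomorphism $\sigma$ identifies the pull-backs of $\sF$
and $\pi^*\sM$. By the cocycle condition, this identification is compatible with the
descent data for the proper surjection $\Gamma\to\stX$. So it descends after a further
Frobenius pull-back.
\end{proof}

\subsection{Proof of Theorem~\ref{T:NAKAI}}
Let $\stR$ be an infinitesimal neighborhood of $R$ that contains the diagonal. It is a
proper relation by (i) and Lemma~\ref{L:S-equiv}. We show that it is negative.

Let $T$ be an integral complete family of maximal variation, with $\dim T>0$. Its
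graph is universally closed over $k$, so $T$ is projective. An integral curve in $T$
either lies in a class or has maximal variation. By Lemma~\ref{L:cocycle} and (iv),
$\sL_T$ is therefore nef, and by (iv) again it is big. By Kodaira's lemma,
$\sL_T^n\cong\sO(A+D)$ with $A$ ample and $D$ an effective Cartier divisor. Since
$\sL_T$ is trivial on the reduced classes, $-D$ is ample on them.

By Theorem~\ref{T:quotient}, Proposition~\ref{P:generic} and Corollary~\ref{C:stein},
there is a separated topological moduli space $\pi\colon\stX\to X$. It is proper by
(i). By Proposition~\ref{P:descent}, $\sL^n\cong\pi^*\sM$ for some $n>0$ and some line
bundle $\sM$. By the uniqueness in Lemma~\ref{L:cocycle}, $\sL_T^n$ is the pull-back of
$\sM$ for every family $T$.

Let $X'\subseteq X$ be an integral closed subspace of dimension $d>0$. By
Lemmas~\ref{L:chow} and~\ref{L:slice}, there is an integral projective family of
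maximal variation that is generically finite onto $X'$. Hence $(\sM^d\cdot X')>0$ by
(iv). The Nakai--Moishezon criterion for algebraic
spaces~\cite[Thm.~3.11]{kollar-proj} shows that $\sM$ is ample. The sheaves
$\pi_*\sL^j$ are coherent by Proposition~\ref{P:coherence}. So
$\bigoplus_{j\geq0}\Gamma(\stX,\sL^j)$ is a finite module over the finitely generated
ring $\bigoplus_{j\geq0}\Gamma(X,\sM^j)$.

For the converse, (i)--(iii) are clear. Condition (iv) holds because a family of
maximal variation maps generically finitely to $X$.\qed


\section{Contractions}\label{S:contractions}
In this section we prove Theorem~\ref{T:CONTRACTIONS}. On the affine cone over $Y$,
every $\Gm$-orbit specializes to the vertex. We add variables of negative weight that
prevent this outside $E$, and then cancel these variables by a unipotent group.

\subsection{Construction}
Let $C\subseteq\AA^{n+1}$ be the cone over $Y\subseteq\PP^n$. Let $f_1,\dots,f_m$ be
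forms of degree $d\geq1$ whose common zero set on $Y$ is $E$. Let $M$ be the vector
space of forms of degree $d+1$, and put
\[
W=\bigl\{(v,w)\in C\times M^m\;:\;w_j(v)=f_j(v)\text{ for all $j$}\bigr\}.
\]
Let $U$ be the additive group of linear maps $u\colon k^{n+1}\to M^m$ such that the
forms $u(v)_j$ vanish at $v$ for all $v$. The formulas
\[
u\cdot(v,w)=(v,w+u(v)),\qquad\lambda\cdot(v,w)=(\lambda v,\lambda^{-1}w)
\]
define an action of $G=U\rtimes\Gm$ on $W$, where $\Gm$ acts on $U$ with weight $-2$.
Let $\stX=[W/G]$.

Let $W^\circ$ be the open subscheme where $v\neq0$. It is an affine bundle over
$C\smallsetminus\{0\}$. For $v\neq 0$, the forms in $M$ that vanish at $v$ are spanned
by the products of forms of degree $d$ with the $v_ax_b-v_bx_a$, and these depend
linearly on $v$. So $U$ surjects onto the vector bundle of translations. It follows
that $\stX^\circ=[W^\circ/G]$ is a gerbe over $Y$.

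\subsection{Proof of Theorem~\ref{T:CONTRACTIONS}}
The gerbe $\stX^\circ$ is universally closed over $k$. So is $[M^m/\Gm]$, which
surjects onto the locus $v=0$. Hence $\stX$ is universally closed.

Let $\widetilde W\subseteq W\times Y$ be the closure of $W^\circ$. Locally on $Y$,
choose a generator $\bar v$ of $\sO(-1)$ and write $v=\lambda\bar v$. On
$\widetilde W$ we have
\[
\lambda\,w_j(\bar v)=f_j(\bar v)\quad\text{for all $j$}.
\]
Over $Y\smallsetminus E$ this forces $\lambda\neq0$, so there $\widetilde W=W^\circ$.
In particular, the orbits over $Y\smallsetminus E$ are closed in $W$. The other points
form the closed subset $N$ where all $f_j(v)$ vanish. Every orbit in $N$ contains a
point $(v,0)$ or $(0,w)$, and hence has the origin in its closure. The S-equivalence
classes are thus $N$ and the orbits over $Y\smallsetminus E$. The set of S-equivalent
pairs is the union of $N\times N$ and the image of $\widetilde W\times_Y\widetilde W$.
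It is closed because $Y$ is proper. This proves (i).

If $\pi\colon\stX\to X$ is a separated topological moduli space, then
$\pi|_{\stX^\circ}$ factors through a morphism $Y\to X$ that contracts exactly $E$.

Conversely, let $c\colon Y\to X$ contract exactly $E$. Let
$\rho\colon\stXt=[\widetilde W/G]\to\stX$ be the projection, and let $\sI$ be
generated by the coordinates of $v$. Take $s$ as in Lemma~\ref{L:gluing} for $r=1$.
The substack $\rho^{-1}(\stX_s)$ lies over $E$, so it maps to a finite subscheme of
$X$ supported at $c(E)$. After pinching this subscheme to a reduced
point~\cite[Thm.~6.1]{artin}, we can glue $\stXt\to Y\to X$ with the constant map on
$\stX_s$. We obtain a universally closed morphism $\stX\to X$ whose non-empty fibers
are the S-equivalence classes. Corollary~\ref{C:stein} now proves (ii).

For a line in $\PP^2$, the scheme $W$ is the hypersurface $w(v)=v_0$ in
$\AA^3\times\AA^6$, where $w$ is a quadratic form. The derivatives of $w(v)-v_0$ with
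respect to $w$ vanish simultaneously only at $v=0$, and there the derivative with
respect to $v_0$ is $-1$. So $W$ is smooth. The line is not contractible, since its
self-intersection is positive.\qed


\begin{thebibliography}{BDHK18}

\bibitem[Alp13]{alper-good}
J.~Alper, \emph{Good moduli spaces for Artin stacks}, Ann. Inst. Fourier
\textbf{63} (2013), 2349--2402.

\bibitem[Alp14]{alper-adequate}
J.~Alper, \emph{Adequate moduli spaces and geometrically reductive group schemes},
Algebr. Geom. \textbf{1} (2014), 489--531.

\bibitem[AHH23]{ahh}
J.~Alper, D.~Halpern-Leistner and J.~Heinloth, \emph{Existence of moduli spaces for
algebraic stacks}, Invent. Math. \textbf{234} (2023), 949--1038.

\bibitem[Art70]{artin}
M.~Artin, \emph{Algebraization of formal moduli: II. Existence of modifications},
Ann. of Math. \textbf{91} (1970), 88--135.

\bibitem[BDHK18]{bdhk}
G.~B\'erczi, B.~Doran, T.~Hawes and F.~Kirwan, \emph{Geometric invariant theory for
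graded unipotent groups and applications}, J. Topol. \textbf{11} (2018), 826--855.

\bibitem[BS17]{bhatt-scholze}
B.~Bhatt and P.~Scholze, \emph{Projectivity of the Witt vector affine Grassmannian},
Invent. Math. \textbf{209} (2017), 329--423.

\bibitem[CM26]{cooper-modin}
G.~Cooper and L.~Modin, \emph{Intrinsic non-reductive geometric invariant theory and
moduli spaces of principal bundles with non-reductive structure groups},
arXiv:2610.38837.

\bibitem[EGA]{ega}
A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique II, III}, Publ.
Math. IH\'ES \textbf{8}, \textbf{11} (1961).

\bibitem[FWZ24]{fwz}
A.~Fernandez Herrero, D.~Wei{\ss}mann and X.~Zhang, \emph{Distinguishing algebraic
spaces from schemes}, arXiv:2411.07169.

\bibitem[HS06]{huneke-swanson}
C.~Huneke and I.~Swanson, \emph{Integral closure of ideals, rings, and modules},
Cambridge University Press, 2006.

\bibitem[Kee99]{keel}
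S.~Keel, \emph{Basepoint freeness for nef and big line bundles in positive
characteristic}, Ann. of Math. \textbf{149} (1999), 253--286.

\bibitem[KM97]{keel-mori}
S.~Keel and S.~Mori, \emph{Quotients by groupoids}, Ann. of Math. \textbf{145}
(1997), 193--213.

\bibitem[Kol90]{kollar-proj}
J.~Koll\'ar, \emph{Projectivity of complete moduli}, J. Differential Geom.
\textbf{32} (1990), 235--268.

\bibitem[Kol97]{kollar-groups}
J.~Koll\'ar, \emph{Quotient spaces modulo algebraic groups}, Ann. of Math.
\textbf{145} (1997), 33--79.

\bibitem[Kol12]{kollar-finite}
J.~Koll\'ar, \emph{Quotients by finite equivalence relations}, with an appendix by
C.~Raicu, in Current developments in algebraic geometry, MSRI Publ. \textbf{59}
(2012), 227--256, arXiv:0812.3608.

\bibitem[Lun73]{luna}
D.~Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France \textbf{33} (1973),
81--105.

\bibitem[Mod25]{modin}
L.~Modin, \emph{Moduli spaces for $\Theta$-strata and non-reductive quotients},
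arXiv:2505.22812.

\bibitem[RG71]{raynaud-gruson}
M.~Raynaud and L.~Gruson, \emph{Crit\`eres de platitude et de projectivit\'e},
Invent. Math. \textbf{13} (1971), 1--89.

\bibitem[Ryd20]{rydh}
D.~Rydh, \emph{A generalization of Luna's fundamental lemma for stacks with good
moduli spaces}, arXiv preprint, 2020.

\bibitem[SS10]{sastry-seshadri}
P.~Sastry and C.~S.~Seshadri, \emph{Geometric reductivity---a quotient space
approach}, arXiv:1012.0418.

\bibitem[Ses72]{seshadri}
C.~S.~Seshadri, \emph{Quotient spaces modulo reductive algebraic groups}, Ann. of
Math. \textbf{95} (1972), 511--556.

\bibitem[SP]{stacks}
The Stacks Project Authors, \emph{Stacks Project},
\url{https://stacks.math.columbia.edu}.

\end{thebibliography}

\end{document}
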